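\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}

\title[Spectral curves of Lagrangian fibrations]{On spectral curves and polarization types of Lagrangian fibrations}
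\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a non-isotrivial algebraic integrable system over $\CC^n$, $n\ge10$, whose very general fiber is a simple abelian variety. We prove that it comes, up to isogeny, from the Jacobians or Prym varieties of a linear system of curves on a Poisson surface if and only if its Hamiltonian vector fields grow at most linearly with the Hamiltonians. Over $\PP^n$ the same proof produces a K3 or abelian surface, for total spaces with arbitrary symplectic singularities. We deduce restrictions on the polarization type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Most Lagrangian fibrations that one can write down are made of curves. One takes a linear system on a surface with a two-form and passes to the Jacobians, or to the Prym varieties of an involution. K3 surfaces give the Beauville--Mukai systems \cite{Muk84}. Poisson surfaces give integrable systems over affine space, such as Hitchin's systems for $\mathrm{SL}_r$ and $\mathrm{Sp}_{2r}$, see \cite{Hit87}, \cite{DM96}. We ask which fibrations arise in this way.

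Let $B=\PP^n$ and let $D\subset B$ be a hyperplane (the \emph{affine case}) or empty (the \emph{compact case}). A \emph{Lagrangian fibration} is a projective surjective morphism $f\colon X\to B\setminus D$ with connected fibers from a symplectic variety $(X,\sigma)$ of dimension $2n$, whose general fiber is Lagrangian. We allow $X$ to have symplectic singularities. The general fiber is an abelian variety.

In the affine case $f=(z_1,\dots,z_n)\colon X\to\CC^n$ is an algebraic integrable system. A relative polarization defines a flat metric on each smooth fiber, so the Hamiltonian vector field of $z_i$ has a length $\|dz_i\|$, which is a function on the base. We say that $f$ has \emph{linear growth} if on a general line in $\CC^n$
\[
\|dz_i\|=O(|z|^{1+\epsilon})\quad\text{as }|z|\to\infty,\ \text{for all $i$ and all }\epsilon>0 .
\]
A \emph{spectral surface} for $f$ is, roughly, a surface $S$ with a rational two-form $\sigma_S$ and a linear system of curves parametrized by $B$, such that the fibers of $f$ are isogenous to the non-constant parts of their Jacobians or Prym varieties, and $\sigma$ is induced by $\sigma_S$. See Definition \ref{spectral}.

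\begin{theo}\label{main}
Let $f$ be a non-isotrivial Lagrangian fibration with $n\ge10$ whose very general fiber is simple.
\begin{enumerate}
\item \emph{(Theorem \ref{affine})} In the affine case, $f$ has linear growth if and only if it has a spectral surface $(S,\sigma_S)$ such that $\sigma_S$ has poles and $S$ is a blow-up of a surface with holomorphic Poisson structure $\sigma_S^{-1}$.
\item \emph{(Theorem \ref{compact})} In the compact case, $f$ has a spectral surface which is a K3 or abelian surface. The linear system is complete, or is a full eigenspace of an antisymplectic involution.
\item \emph{(Theorem \ref{types})} In the compact case, let $(d_1,\dots,d_n)$ with $d_1=1$ be the polarization type of $f$. Then $d_{n-3}/d_4$ is a power of two, and each prime factor of $d_n$ is at most $7$ or divides $n+1$.
\end{enumerate}
\end{theo}

The main point is (1). Surfaces were recovered from integrable systems by Hurtubise \cite{Hur96}, Hurtubise and Markman \cite{HM98} and Sawon \cite{Saw15}, who assume that the fibers are Jacobians or Prym varieties. Here no curve is given, and nothing is assumed about the polarization, the singular fibers or a $\CC^*$-action.

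Polarization types of Lagrangian fibrations were studied by Wieneck \cite{Wie16}, \cite{Wie18} with a view to classifying compact hyperk\"ahler manifolds. For such manifolds much more is now known. After the proofs of the SYZ conjecture \cite{EM26} and of the conjecture on the base \cite{Ope26}, Fu, Wang and Zheng \cite{FWZ26} classified those with $n\ge10$ and $b_2\ge23$. Engel and Marquand \cite{EMq26} report on a classification of all those with $b_2\ge5$, in which a surface is also recovered from the fibration. So the content of (2) and (3) lies in the singular case.

Our starting point is the method of \cite{FWZ26}. The finite local system on the space of lines, the evaluation maps, the use of cup products in degree three to find a curve in the fiber, and the passage from its tangents to a surface are all due to these authors. We reprove what we need, since their hypotheses are not available to us. Three things are new: linear growth as a substitute for compactness, an analytic argument showing that the discriminant is not a union of hyperplanes, and the study of the resulting surface, whose two-form may have both zeros and poles.

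Some bound on $n$ is needed because of the intermediate Jacobian fibrations of cubic fourfolds \cite{LSV17}, where $n=5$. We do not know whether Theorem \ref{main} holds for $6\le n\le9$.

Section \ref{s:fib} collects the Hodge theory of $f$, and section \ref{s:hyp} treats the discriminant. In sections \ref{s:lines} and \ref{s:curves} we restrict $f$ to lines and find curves in the fibers. The surface is constructed in section \ref{s:surf}, and section \ref{s:pol} deals with polarization types.

\section{Symplectic varieties and their fibrations}\label{s:fib}

In this section we translate the hypotheses into Hodge theory. Throughout, $f$ is as in Theorem \ref{main}. In the affine case we assume linear growth, except when proving the converse in Theorem \ref{affine}.

Let $V$ be the variation of Hodge structure formed by the groups $H^1(X_x,\QQ)$ of the smooth fibers, with polarization $\theta$ and Hodge bundle $\cF=F^1$. Let $\Delta$ be the union of the prime divisors other than $D$ around which $V$ has nontrivial monodromy. Then $V$ extends to $U=B\setminus(\Delta\cup D)$. Its monodromy group is generated by the local monodromies around $\Delta$, and $\Delta\neq\emptyset$ as $f$ is not isotrivial.

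Contraction with $\sigma$ identifies the tangent bundle with $\cF$. A flat local section $\gamma$ of $V^*_\CC$ gives the closed one-form $da_\gamma=\int_\gamma\sigma$. Closedness means that $C(u,v,w)=\theta(\nabla_uv,w)$ is a symmetric cubic form \cite{DM96}. We write $\|\cdot\|$ for Hodge norms.

The \emph{upper} and \emph{lower} canonical extensions along a divisor are those with residues in $(-1,0]$ and $[0,1)$. Outside codimension two in $B\setminus D$, the tangent bundle is the upper extension of $\cF$. Dually, $\Omega^1$ is the lower extension of $V^*_\cO/F^0$. For smooth $X$ this is Matsushita's theorem $R^1f_*\cO_X\cong\Omega^1$, see \cite{Mat05}, \cite{Sch23}, combined with \cite[Thm.~2.6]{Kol86}. In general replace $X$ by a $\QQ$-factorial terminalization. Its singular locus has codimension at least four \cite{Nam01} and is a union of symplectic leaves \cite{Kal06}. Functions on the base Poisson commute on each leaf, so the singular locus has image of dimension at most $n-2$, and the smooth case applies.

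For a line $\ell$ meeting $U$ let $\cF_\ell$ be the upper extension of $\cF|_{\ell\cap U}$, and write $H^1(\ell,V)$ for $H^1(\ell,j_*V)$. By \cite{Zuc79},
\begin{equation}\label{zucker}
\begin{gathered}
H^1(\ell,V)^{2,0}=H^0(\cF_\ell(-2)),\\
H^1(\cF_\ell(-2))=0\iff V|_\ell\text{ has no fixed part}.
\end{gathered}
\end{equation}

The first part of the next lemma also follows from the classification of general singular fibers \cite{HO09}.

\begin{lem}\label{local}
Let $u=0$ define $\Delta$ near a smooth point of $\Delta\cup D$. Let $T$ be the local monodromy on $V^*$ and $N$ the logarithm of its unipotent part.
\begin{enumerate}
\item Either $T$ is unipotent and $\rk(T-1)=1$, or $T-1$ has rank two and is invertible on its image.
\item Let $\Lambda_0$ be the lattice of integral vectors in $\im(T-1)\cap\ker N$. There is $\alpha\in(0,1]$, with $e^{2\pi i\alpha}$ an eigenvalue of $T$ on $\Lambda_0$, such that
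\[
a_\gamma=\mathrm{const}+u^\alpha\varphi_\gamma+\text{terms of higher order in }u\qquad(\gamma\in\Lambda_0),
\]
and $\gamma\mapsto\varphi_\gamma$ embeds $\Lambda_0$ discretely in $\CC$. Moreover $\|du\|=O(|u|^{1-\alpha})$.
\item If $\eta$ is a holomorphic vector field tangent to $\Delta$, then all periods $\eta(a_\gamma)$, $\gamma\in V^*$, are bounded in sectors.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ be a generalized eigenvector with eigenvalue $e^{2\pi i\beta}$, $\beta\in(0,1]$. The forms $\omega_\gamma=u^{1-\beta}(da_\gamma-\frac{\log u}{2\pi i}da_{N\gamma})$ are the images of the generators of the lower extension. So they are holomorphic and generate $\Omega^1$. Since the $da_\gamma$ are closed, $\omega_\gamma$ is proportional to $du$ along $u=0$ if $\beta<1$ or $\gamma\in\im N$. This gives (3).

Let $2r$ be the dimension of the non-unipotent part of $T$, and $r'$ the rank of $N$ on the unipotent part. In the limit mixed Hodge structure, the non-unipotent part and the image of $N$ contribute $r+r'$ dimensions to $\mathrm{gr}_F^{-1}$. They map to the line $\CC\,du$, so $r+r'=1$. This is (1).

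Let $\alpha$ be the exponent $\beta$ which carries this dimension. A nonzero real vector in $\Lambda_0\otimes\mathbb R$ is not in the limit of $F^0$, and the expansion in (2) follows. Finally, $du$ is a unit times $\omega_\gamma$ modulo $u$ for an eigenvector $\gamma\in\Lambda_0\otimes\CC$. Its norm $\|\gamma\|$ is bounded as $N\gamma=0$, and so are the norms of all sections of the lower extension of $V^*_\cO/F^0$.
\end{proof}

\begin{lem}\label{end}
The local system $V_\CC$ is irreducible, and $\End(X_x)=\ZZ$ for very general $x$.
\end{lem}

\begin{proof}
The monodromy normalizes the division algebra $\End(X_x)_\QQ$. For $d$ in this algebra and $T$ as above, $TdT^{-1}-d$ has rank at most four, so it is zero. Hence it suffices to show that the commutant $R$ of the monodromy is $\QQ$. Since $V$ is a simple variation, $R$ is a simple algebra \cite{Del87}. It acts on $\im(T-1)$, so it is $\QQ$, a quadratic field or $M_2(\QQ)$.

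If $R=M_2(\QQ)$, then $V_\CC=V_0\otimes\CC^2$ as complex variations, and one factor has a single Hodge type. So $X_x$ is not simple or $f$ is isotrivial. If $R$ is real quadratic, then $T=-1$ on $\im(T-1)$. So $T$ has determinant $-1$ on each of the two symplectic summands of $V_{\mathbb R}$, which is absurd. If $R$ is imaginary quadratic, then $V_\CC$ is the sum of two isotropic subvariations. The form $C$ vanishes when two of its arguments lie in the same summand. So $C=0$ and $f$ is isotrivial.
\end{proof}

\begin{lem}\label{hodge}
Outside codimension two, the upper extension of $\cF$ to $B$ is $T_B(-\log D)$. Local sections of $\Omega^1_B(\log D)$ have bounded norm near every point of $B$.
\end{lem}

\begin{proof}
In the affine case $T_B(-\log D)=\cO(1)^n$, and linear growth says exactly that the upper extension is contained in it. On a general line $V$ has no fixed part. So all summands of $\cF_\ell$ have positive degree by \eqref{zucker}, and the inclusion is an equality.

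For a holomorphic one-form $\omega$ on an open subset of $U$, the function $\log\|\omega\|$ is plurisubharmonic by Griffiths' curvature formula. If $\omega$ is a section of $\Omega^1_B(\log D)$, this function is locally bounded above outside codimension two, hence everywhere.
\end{proof}

So on a general line $\cF_\ell=\cO(1)^n$ in the affine case, and $H^1(\ell,V)^{2,0}=0$. In the compact case $\cF_\ell=\cO(2)\oplus\cO(1)^{n-1}$. Then $H^1(\ell,V)^{2,0}$ is spanned by the restriction of the class of $\sigma$ in $H^1(U,V_\CC)$, which is flat as $\ell$ varies.

\section{Hyperplanes in the discriminant}\label{s:hyp}

The purpose of this section is to show that $\Delta$ has simply tangent lines.

\begin{prop}\label{nonlinear}
Some component of $\Delta$ is not a hyperplane.
\end{prop}

\begin{proof}
Suppose that all components are hyperplanes. Fix one of them, $H=\{u=0\}$, with the data $\Lambda_0,\alpha,\varphi$ of Lemma \ref{local}. Each $\varphi_\gamma$ is a multivalued section of $\cO_H(-\alpha)$ on the complement of finitely many hyperplanes of $H$.

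\emph{Step 1.} Let $z(t)$ be an arc in $H$ which is transversal to one of these hyperplanes at a general point. We claim that for $0\neq\gamma\in\Lambda_0$ the function $\varphi_\gamma(z(t))$ does not decay like a positive power of $t$.

The plurisubharmonic function $\log\|du\|-(1-\alpha)\log|u|$ is locally bounded above outside codimension two by Lemmas \ref{local} and \ref{hodge}. So $\|du\|=O(|u|^{1-\alpha})$ near $z(0)$ as well. Consider the arc $(u,z)=(t^k,z(t))$ with $t>0$. Since $a_\gamma$ has regular singularities, for large $k$ we get
\[
\|\gamma\|=\sqrt2\,\|da_\gamma\|\le c\,|\varphi_\gamma(z(t))|+O(t).
\]
The Hodge norm of a flat vector decays at most logarithmically, and the claim follows.

\emph{Step 2.} We define a single-valued section $P$. If $\Lambda_0=\ZZ\gamma$, put $P=\varphi_\gamma^{-2}$. If $T$ has order $3$ or $6$ on $\Lambda_0$, put $P=\varphi_\gamma^{-6}$ for some $\gamma\ne0$, and if it has order $4$, put $P=\varphi_\gamma^{-4}$. These are single-valued because the monodromy along $H$ commutes with $T$. In the remaining case $\Lambda_0$ has rank two and $\alpha=\frac12$, and we let $P=g_2^3-27g_3^2$ be the discriminant of the lattice $\varphi(\Lambda_0)$.

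By Step 1, $P$ has no poles. In the last case the same holds for $g_2$ and $g_3$, because the periods of a minimal Weierstrass equation are $O(|t|^{-5/6})$. So $P$ is a product of at most six linear forms, which have a common zero $p\in H$. On a general line in $H$ through $p$, the section $P$ vanishes only at $p$. Hence the lattice $\varphi(\Lambda_0)$ is constant on the complementary affine line. In affine coordinates centered at $p$, this says that $u^\alpha\varphi_\gamma$ is homogeneous of degree zero.

\emph{Step 3.} Blow up $p$ and write $u=rv$, where $r=0$ is the exceptional divisor. By Step 2, $\Lambda_0$ is invariant under the monodromy around $r=0$. For a suitable eigenvector $\gamma\in\Lambda_0\otimes\CC$, the meromorphic function $v^{1-\alpha}\partial_va_\gamma$ restricts on $v=0$ to a nonzero function independent of $r$. So it does not vanish along $r=0$, and $\partial_ua_\gamma=r^{-1}\partial_va_\gamma$ has a pole there. If $p\in D$ we take $\partial_u$ tangent to $D$. Thus for a general line $\ell$ through $p$, the section $\partial_u$ of $T_B(-\log D)|_\ell$ is not a section of $\cF_\ell$ at $p$. With the norm bound of Lemma \ref{hodge} we get
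\[
\cF_\ell\subsetneq T_B(-\log D)|_\ell .
\]
In the compact case $\cF_\ell$ contains $T_\ell=\cO(2)$. Indeed, all general lines have the same area in the Hodge metric, namely the squared norm of the flat class $\sigma$. So $\ell$ has finite area by Fatou's lemma, and square integrable sections of $\cF$ lie in $\cF_\ell$.

In both cases $\cF_\ell$ has a summand of degree at most zero, so $V|_\ell$ has a fixed part by \eqref{zucker}. The very general fiber is simple, so $V$ is constant on the general line through $p$. In particular all components of $\Delta$ contain $p$, and if $p\notin D$ there is no monodromy around $D$.

\emph{Step 4.} Let $\eta\neq0$ be a global section of $T_B(-\log D)$ tangent to the lines through $p$. Then $C(\eta,\cdot,\cdot)=0$, so $\nabla\eta$ takes values in $\cF$ by the symmetry of $C$. Therefore $\|\eta\|^2=i\theta(\eta,\bar\eta)$ is plurisubharmonic, with Levi form $\|\nabla\eta\|^2$. It is bounded near smooth points of $\Delta$ by Lemma \ref{local}(3). It is bounded near general points of $D$, because either the monodromy is trivial there, or $p\in D$ and $\eta$ vanishes along $D$ as a section of the upper extension. So $\|\eta\|$ is constant and $\eta$ is flat. This contradicts Lemma \ref{end}.
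\end{proof}

\section{Lines in the base}\label{s:lines}

In this section we carry over the constructions of \cite[\S\S2--3]{FWZ26} to our setting. We use Brylinski's theorem \cite{Bry86}. The Radon transform induces a bijection between the non-constant simple perverse sheaves on a projective space and those on its dual. The conormal varieties of dual subvarieties have the same multiplicity in the two characteristic cycles.

Let $\Gr$ be the Grassmannian of lines in $B$, and let $W$ be the non-constant part of the variation $H^1(\ell,V)$ on a dense open subset of $\Gr$. It has type $(1,1)$ by the end of section \ref{s:fib}, so its monodromy group $G$ is finite. We regard $W$ as a rational representation of $G$ with an invariant inner product. A \emph{rotation} is an orthogonal map of determinant one whose fixed space has codimension two.

\begin{lem}\label{inertia}
The representation $W$ is nonzero and absolutely irreducible. The group $G$ contains an element $g$ which is a reflection or a rotation of order at least three.
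\end{lem}

\begin{proof}
Let $\Pi\subset B$ be a very general plane and let $\mathcal R$ be the simple perverse sheaf on $\Pi^\vee$ corresponding to $\IC(V|_\Pi)$. The constant part of $H^1(\ell,V)$ is $\IH^1(B,V)=\IH^1(\Pi,V)$, both over $\Gr$ and over $\Pi^\vee$. So the generic stalk of $\mathcal R$ is $W$, and $W_\CC$ is irreducible or zero.

By Proposition \ref{nonlinear}, some component of $\Delta\cap\Pi$ has a dual curve. Its conormal variety has multiplicity $\rk(T-1)\in\{1,2\}$ in the characteristic cycle of $\mathcal R$. If $W=0$, then $\mathcal R$ is supported on this curve and has rank at most two. The inverse transform embeds $V_x$ in a sum of Hodge structures of rank at most two, which contradicts simplicity.

Let $g$ be the monodromy of $W$ around the dual curve. As $g$ has finite order, the vanishing cycles of $\mathcal R$ there are $\im(g-1)$. By the Thom--Sebastiani formula at a simple tangency, they are also $\im(T-1)$ with monodromy $-T$. Now apply Lemma \ref{local}(1).
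\end{proof}

Let $\cG$ be the $G$-cover of an open subset of $\Gr$ which trivializes $W$, and $I\to\cG$ the universal line. For general $x\in U$ let $\Sigma_x\cong\PP^{n-1}$ be the space of lines through $x$, and $P_x$ its normalization in $\cG$. An irreducible finite cover of a Grassmannian of lines stays irreducible over the lines through a general point \cite[Lem.~3.1]{FWZ26}. In particular $P_x$ is irreducible.

Let $A=T^*U/V^*_\ZZ$ be the Albanese family of $f$, with its canonical symplectic form $\sigma_A$. By the Lefschetz $(1,1)$-theorem, the rational $(1,1)$-classes in $H^1(\ell,V)$ form the Mordell--Weil group of $A|_\ell$ tensored with $\QQ$. Apply this to the generic line. For $s$ in a suitable lattice of $W$ we get rational maps $\varepsilon_s\colon I\dashrightarrow A$ over $B$, which are additive and equivariant in $s$. Let $e_s\colon P_x\dashrightarrow A_x$ be the restriction.

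\begin{lem}\label{eval}
\begin{enumerate}
\item The form $\varepsilon_s^*\sigma_A$ is the pullback of a closed two-form $\sigma_s$ on $\cG$. On $T_\ell\cG=H^0(\cO_\ell(1))\otimes H^0(N_\ell(-1))$ it is the product of the area form and a quadratic form $Q_s$, and $\rk de_s=\rk Q_s$.
\item The $e_s$ are morphisms, and the map $V_x\otimes W\to H^1(P_x,\QQ)$, $a\otimes s\mapsto a_s:=e_s^*a$, is injective.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{hodge}, the Lie algebra of the N\'eron model of $A$ is $\Omega^1_B(\log D)$ in codimension one. A multiple of $\varepsilon_s$ meets the identity components, so it lifts locally to this bundle. Hence $\varepsilon_s^*\sigma_A$ is holomorphic on $I$, apart from a logarithmic pole along the section over $D$. Since $K_\ell(D)$ has negative degree, it is a pullback from $\cG$.

Let $v$ be tangent to $P_x$, and let $\tilde y$ be a tangent vector of $I$ over $y\in T_xB$. Then
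\begin{equation}\label{de}
\langle de_s(v),y\rangle=\sigma_s(v,\tilde y).
\end{equation}
So for each $x\in\ell$ the normal fields vanishing at $x$ form an isotropic subspace, and (1) follows.

By \eqref{de} the direction of $\ell$, viewed as a one-form on $A_x$, annihilates the image of $de_s$. On a resolution of $e_s$, a curve contracted in $P_x$ thus has an image on which a nonzero one-form vanishes. For very general $x$ the variety $A_x$ is simple, so this image is a point. Hence $e_s$ is a morphism for general $x$. If it were constant for general $x$, then $\varepsilon_s$ would come from a rational section over $B$, and $s$ would be invariant. So the map in (2) is nonzero. It is injective because $V$ and $W$ are absolutely irreducible.
\end{proof}

We compute in the image $\bar H^*$ of $H^*(P_x,\CC)$ in the cohomology of a resolution. Let $h$ be the hyperplane class of $\Sigma_x$. For $\tau=\sum s\otimes s'\otimes s''\in W^{\otimes3}$ put $(a\otimes b\otimes c)_\tau=\sum a_sb_{s'}c_{s''}$. We view $\theta$ as an element of $V_x^{\otimes 2}$.

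\begin{lem}[{cf.\ \cite[Prop.~3.5, Lem.~3.6]{FWZ26}}]\label{cubic}
Let $\mu\colon W\to W^{\otimes3}$ be $G$-equivariant.
\begin{enumerate}
\item $(a\otimes b\otimes c)_{\mu(s)}=0$ for all $a,b,c\in\cF_x$.
\item There is a constant $\kappa$ with $(\theta\otimes c)_{\mu(s)}=\kappa\,h\,c_s$ for all $c\in V_x$ and $s\in W$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $\bar H^3$ is the pure quotient of $H^3(P_x)$, so it embeds in $\IH^3(P_x)$, see \cite{Web04}. The multiplicity space of $W$ in the latter is $\IH^3(\Sigma_x,W)$. By the decomposition theorem, $\IC(W)$ is a summand of the direct image of $\IC(V)$ from the universal line to $\Gr$. Restrict this to $\Sigma_x$, which is transversal to the strata, and over which the universal line is the blow-up of $B$ at $x$. We find that, as a variation in $x$ and up to Tate twists, $\IH^3(\Sigma_x,W)$ is a summand of $\IH^4(B,V)\oplus V_x$. So $\mu$ defines a morphism of variations
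\[
V^{\otimes3}\longrightarrow(\text{constant})\oplus V(-1).
\]
The second summand has no part of type $(3,0)$. If the first component were nonzero on $\cF^{\otimes3}$, there would be a nonzero flat tensor lying in the third tensor power of one Hodge summand of $V^*_\CC$. Its contractions would span a proper flat subspace, against Lemma \ref{end}. This gives (1).

By the same lemma, the morphisms from $V(-1)$ to the right hand side form a line. The morphism $c\mapsto(s\mapsto hc_s)$ is nonzero by Lemma \ref{eval}(2) and the Hodge--Riemann relations, so it spans this line. This gives (2).
\end{proof}

\section{Curves in the fibers}\label{s:curves}

We now show that one of the evaluation maps has very small image.

\begin{prop}\label{curve}
There is $s\in W$ such that $e_s(P_x)$ is a curve.
\end{prop}

\begin{proof}
Choose a decomposition $W=W_1\oplus\dots\oplus W_m$ over $\QQ$ whose summands are permuted by $G$, with $k=\dim W_1$ minimal. Let $q_j\in W_j^{\otimes2}$ be the inverse of the inner product, and put $\mu(s)=q_j\otimes s$ for $s\in W_j$. Let $\nu\ge1$ be the dimension of the image of the map $P_x\to A_x^k$ given by a basis of $W_1$. Summing over an orthonormal basis of $W_1\otimes\mathbb R$, put
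\[
(a\cdot b)=\sum a_sb_s,\qquad\Theta=\sum e_s^*\theta .
\]
The class $\Theta$ is pulled back from an ample class on $A_x^k$, so $\Theta^j\neq0$ exactly for $j\le\nu$.

Lemma \ref{cubic}(2) gives $\Theta c_s=\kappa hc_s$ for $s\in W_1$. Hence $\Theta^j=\kappa^{j-1}h^{j-1}\Theta$, and $\nu$ is $1$ or $n-1$. If $\nu=1$ we are done, so let $\nu=n-1$. Then the holomorphic forms $c_s$ with $s\in W_1$ span the cotangent space at a general point. For $a,b\in\cF_x$ the two-form $(a\cdot b)$ has zero product with all of them by Lemma \ref{cubic}(1), so it vanishes. Thus the morphism of Hodge structures $a\wedge b\mapsto(a\cdot b)$ has image of type $(1,1)$. For very general $x$ the Picard number of $A_x$ is one by Lemma \ref{end}. So $(a\cdot b)$ is a nonzero constant times $\theta(a,b)\Theta$ for all $a,b\in V_x$. Since $(a\cdot b)^{k+1}=0$, we get
\[
k\ge n-1\ge9 .
\]

The element $g$ of Lemma \ref{inertia} therefore preserves each $W_j$. It is nontrivial on exactly one of them, say $W_1$. Let $G_1$ be the group induced on $W_1$ by its stabilizer, and $G_0$ the normal closure of $g$ in $G_1$. By minimality of $k$, the group $G_1$ is primitive over $\QQ$. So $W_1$ is isotypic under $G_0$, and $g$ is nontrivial on every irreducible summand of $W_1\otimes\mathbb R$. Hence there is only one such summand.

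We use the classification of finite reflection groups and of finite rotation groups \cite{LM16}. In dimension $k\ge9$, an irreducible group of either kind is one of the following: a Weyl group of type $A_k$, $B_k$ or $D_k$, its subgroup of determinant one, one of the unitary reflection groups $G_{33}$, $G_{34}$, or a group which permutes the summands of a decomposition into planes. The rotations in $G_{33}$ and $G_{34}$ have order two. In the last case all conjugates of $g$ would preserve each plane. For the types $B_k$ and $D_k$ the normalizer permutes the coordinate lines, against primitivity. So $G_0$ is the symmetric or alternating group on $k+1$ letters, and $G_1$ permutes the standard weights $w_0,\dots,w_k\in W_1$ up to sign.

Now apply Lemma \ref{cubic} to $\mu(s)=\sum(s,w)\,w^{\otimes3}$, where $w$ runs through the weights of all the $W_j$. Write $a_i$ for $a_{w_i}$ and $\theta_i$ for $e_{w_i}^*\theta$. Taking $s=w_1-w_2$ gives
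\begin{align}
a_1b_1c_1&=a_2b_2c_2&&(a,b,c\in\cF_x),\label{r1}\\
\theta_1a_1-\theta_2a_2&=\kappa h(a_1-a_2)&&(a\in V_x),\label{r2}
\end{align}
with a new constant $\kappa$. At a general point let $S_i$ be the span of the holomorphic forms $a_i$, and let $\rho=\dim S_i$. The $S_i$ span the cotangent space. So by double transitivity $S_1\ne S_2$ unless $\rho=n-1$.

If $\rho\ge3$, then \eqref{r1} gives $S_1=S_2$, so $\rho=n-1$. The differentials of $e_{w_1}$ and $e_{w_2}$ are then injective and have the same third exterior power. So they differ by a cube root of unity, which contradicts Lemma \ref{eval}(2).

Let $\rho=2$. Then $\theta_i^2a_i=0$, while $\theta_1\theta_2^2h^{n-4}$ and $\theta_1^2\theta_2h^{n-4}$ are positive because $S_1\neq S_2$. Multiplying \eqref{r2} by $\theta_2^2$ gives $(\theta_1-\kappa h)\theta_1\theta_2^2=0$. Hence $0=\theta_1^3\theta_2^2=\kappa^2h^2\theta_1\theta_2^2$, and $\kappa=0$. Multiplying \eqref{r2} by $\theta_2$ now gives $\theta_1\theta_2a_1=0$ for all $a$. So $\theta_1^2\theta_2=0$, a contradiction. Therefore $\rho=1$.
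\end{proof}

\section{The spectral surface}\label{s:surf}

In this section the curves of Proposition \ref{curve} are assembled into a surface. Write $B$ as the space of lines in a vector space $L$. In the affine case let $L'\subset L$ be the hyperplane defining $D$, and $o\in B^\vee$ the corresponding point. In the compact case put $L'=L$.

\begin{defin}\label{spectral}
A \emph{spectral surface} for $f$ consists of the following data.
\begin{itemize}
\item A smooth projective surface $S$ with an automorphism $\iota$ of order $e\in\{1,2\}$. Forms and classes are called \emph{odd} if $e=1$ or if they are anti-invariant.
\item A line bundle $H$ and an embedding of $L$ as a base point free space of invariant sections of $H$. We write $C_b$ for the curve defined by $b\in L$.
\item An odd rational two-form $\sigma_S$ such that $l\sigma_S$ is a regular section of $K_S+H$ for all $l\in L'$.
\item An isomorphism of $V$ with the non-constant part of the variation $H^1(C_b,\QQ)^{\mathrm{odd}}$, which sends the tangent vector $l\in L/\CC b$ to $\Res(l\sigma_S/b)$.
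\end{itemize}
\end{defin}

We first allow more general coefficients.

\begin{prop}\label{surface}
There are a nondegenerate surface $Y\subset B^\vee$, an irreducible rational local system $\cL$ with finite monodromy on an open subset of $Y$, and a rational two-form $\sigma_S$ with values in $\cL$, with the following property. The variation $V$ is the non-constant part of the first cohomology of the normalized hyperplane sections with coefficients in $\cL$, and the tangent vector $l$ corresponds to $\Res(l\sigma_S/b)$.
\end{prop}

\begin{proof}
Take $s$ as in Proposition \ref{curve}. Then $Q_s$ has rank one, so its kernel defines a hyperplane $y(\ell)\supset\ell$. The kernel of $\sigma_s$ is the tangent space to the lines in $y(\ell)$, and it is integrable as $\sigma_s$ is closed. The lines of a leaf sweep out a hypersurface whose tangent hyperplane along $\ell$ is $y(\ell)$. An $(n-2)$-dimensional family of these lines passes through its general point, so the hypersurface is this hyperplane. Thus $y\colon\cG\dashrightarrow B^\vee$ is constant on the leaves, and its image is a surface $Y$.

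Let $Y'\to Y$ be a smooth model of the Stein factorization. The form $\sigma_s$ descends to $Y'$. Let $\cC\subset Y'\times B$ be the universal hyperplane section. The general fiber of $I\dashrightarrow\cC$ is irreducible by \cite[Lem.~3.1]{FWZ26}, applied to the lines in $y$. By \eqref{de} it is contracted by $\varepsilon_s$. We obtain a map $\cC\dashrightarrow A$ over $B$ which pulls $\sigma_A$ back to $\sigma_s$ and is not constant on the general curve. Since $A_x$ is simple, $V$ embeds in the first cohomology of the curves. The equality of two-forms says that $l$ is sent to $\pm\Res(l\sigma_s/b)$. In particular $Y$ is nondegenerate.

Finally, project to an irreducible summand $\cL$ of the direct image of $\QQ_{Y'}$ on which this embedding is nonzero. By Brylinski's theorem $V$ is the whole non-constant part.
\end{proof}

Let $S$ be a smooth equivariant model of the Galois cover of $Y$ which trivializes $\cL$. Let $H$ be the pullback of $\cO(1)$, and $K=K_S$. For the moment \emph{odd} means equivariant with values in $\cL$. Let $2q$ be the dimension of $H^1(S)^{\mathrm{odd}}$, which is the constant part of $H^1(C_b)^{\mathrm{odd}}$. Put $m=\deg Y\ge n-1\ge9$.

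The universal curve over $B$ is a projective bundle over $S$, and its relative canonical bundle is $(K+H)\boxtimes\cO_B(1)$. By \cite[Thm.~2.6]{Kol86} and Lemma \ref{hodge}, the odd part of its direct image is $T_B(-\log D)\oplus\cO^q$ outside codimension two. Twisting by $\cO(-1)$ and taking sections gives
\begin{equation}\label{adjoint}
H^0(S,K+H)^{\mathrm{odd}}=L'\cdot\sigma_S .
\end{equation}
So $\sigma_S$ is holomorphic in the compact case. In the affine case it has poles, and all of them lie over $o$.

\begin{lem}\label{rankone}
The local system $\cL$ has rank one. If $Y$ is a cone, then $q=0$. Suppose that $Y$ is covered by lines and is not a cone, and let $F\subset S$ be the preimage of a general line. Then $F$ is an elliptic curve disjoint from $\dv\sigma_S$, the class $H-F$ is nef and big, and $q\le1$.
\end{lem}

\begin{proof}
Let $r=\rk\cL$. If $Y$ is not covered by lines, its dual variety is a hypersurface different from $D$. By the Picard--Lefschetz formula, the monodromy $T$ of $V$ around it is unipotent, and $\rk(T-1)=r$ by Brylinski's theorem. So $r=1$ by Lemma \ref{local}.

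Otherwise $Y$ is the birational image of a $\PP^1$-bundle over a curve of genus $g_0$, and we may assume that $S$ maps to this bundle. On a general fiber $\cL$ has no invariants, since otherwise it would be pulled back from the base curve and $V$ would be constant. Let $g_1$ be the number of independent odd holomorphic forms on $F$. Then $q\le g_1$, and $h^0(F,K+H)^{\mathrm{odd}}=g_1+r$.

If $Y$ is not a cone, then $H$ is ample on the bundle, and so $H-F$ is nef and big. By Kawamata--Viehweg vanishing, all sections of $K+H$ on $F$ extend to $S$. Thus $g_1+r\le2$ by \eqref{adjoint}. Since $F$ avoids the poles of $\sigma_S$, we have $g_1\geq1$. So $r=g_1=1$, and the assertions follow.

Let $Y$ be a cone and $E_0$ the contracted section, so that $H\equiv E_0+mF$. On a fiber, the codimensions of the fixed spaces of the local monodromies of $\cL$ add up to $2r+2g_1$, and $E_0$ contributes at most $r$. Every other curve $\Gamma$ has $H\cdot\Gamma\ge mF\cdot\Gamma$. The Euler characteristic of a hyperplane section gives
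\[
2n+2q\ge r(2g_0-2)+m(r+2g_1).
\]
Since $n\le m+1$ and $m\ge9$, this forces $g_1=q=0$ and $r\le2$. So $\sigma_S$ has a pole on $F$ and the vertex is $o$. Hence $L'\sigma_S$ restricts to a space of dimension one on $F$.

As $r\le2$, the ramification index over $E_0$ is at most $6<m$. Thus on a log resolution the round-down of the pullback of $\frac1mE_0$ is disjoint from $F$. Since $H-F-\frac1mE_0$ is nef and big, vanishing shows again that all sections on $F$ extend. So $r=1$.
\end{proof}

Therefore $S\to Y$ has degree $e\le2$, and $S$ is a spectral surface. It remains to study the zero divisor $A_0$ of $\sigma_S$. Call a curve \emph{contracted} if it has degree zero on $H$.

\begin{lem}\label{regular}
If $q=0$, then all components of $A_0$ are contracted.
\end{lem}

\begin{proof}
Let $C=C_b/\iota$ for general $b$. The odd forms on $C_b$ are the sections of $K_C+\eta$, where $\eta$ defines the double cover, or $\eta=0$ if $e=1$. As $q=0$, all of them are residues of forms $l\sigma_S/b$. So the moving part of $|K_C+\eta|$ maps $C$ birationally to $\PP^{n-1}$, and a point of $A_0\cap C_b$ gives a base point $p$. This is impossible for $e=1$.

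For $e=2$ it means that $p-\eta$ is effective. Then either $\eta=p$ and $2p$ is equivalent to the reduced branch divisor, or $\eta=p-p'$ and $2p\sim2p'$. In both cases $C$ is hyperelliptic and the moving part is contained in $|K_C|$. So it is not birational, a contradiction.
\end{proof}

For $q>0$ we use Reider's method.

\begin{lem}\label{reider}
Let $M$ be a line bundle on $S$ generated by a space of invariant sections, with $M^2\ge5e$. Let $\Gamma$ be a curve with $M\cdot\Gamma>0$ on which all odd sections of $K+M$ vanish. Then one of the following holds.
\begin{enumerate}
\item[(a)] $\Gamma$ is a component of multiplicity one of an effective divisor $E$ with $M\cdot E\le e$ and $\cO_E(E)\cong\cO_E$.
\item[(b)] A general point of $\Gamma$ lies on another curve, which has degree at most $e$ on $M$ and is mapped onto a line.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p\in\Gamma$ be general. If $p$ is a base point of $K+M$, put $Z=\{p\}$. This is the case if $e=1$ or $\iota p=p$. Otherwise $K+M$ does not separate $Z=\{p,\iota p\}$. Reider's construction \cite{Rei88} gives an effective divisor $E\supset Z$ with $M\cdot E\le|Z|$, such that $E^2=0$ in case of equality. It also gives a vector bundle $\mathcal E$ with exact sequences
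\[
0\to\cO\to\mathcal E\to M\otimes I_Z\to0,\qquad 0\to M(-E)\to\mathcal E\to\cO(E)\otimes I_\xi\to0 .
\]

Suppose that a component of $E$ other than $\Gamma$ and $\iota\Gamma$ meets $Z$. It has positive degree on $M$. If it were mapped isomorphically to a conic, it would be the only component of positive degree. It would then contain $p$ and $\iota p$, which have the same image. So it is mapped onto a line, and (b) holds.

Otherwise $E$ contains $\Gamma\cup\iota\Gamma$, which has degree at least $|Z|$. So these curves have multiplicity one, the other components have degree zero, and $E^2=0$. Comparing second Chern classes gives $\xi=\emptyset$. The section of $\mathcal E$ then restricts to a section of $M(-E)|_E$ which vanishes exactly on $Z$. So does a general one of the given sections of $M$ through $p$. Hence $\cO_E(E)$ is trivial.
\end{proof}

A divisor $E$ as in (a) is nef. If it is contained in the fibers of a fibration, it is a sum of full fibers, because $\cO_{F'}(F')$ has order exactly $k$ for a fiber $kF'$ of multiplicity $k$.

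\begin{prop}\label{negative}
The components of $A_0$ have negative definite intersection matrix. In the compact case they are all contracted.
\end{prop}

\begin{proof}
We may assume that some component is not contracted. By Lemmas \ref{rankone} and \ref{regular}, $q>0$ and $Y$ is not a cone. Blow up $S$ so that the preimage of $y$ is a divisor $Z_y$ whenever $y=o$ or $y$ is the image of a contracted curve. Put $Z_o=0$ in the compact case. Then $\dv\sigma_S+Z_o\ge0$ by \eqref{adjoint}.

Apply Lemma \ref{reider} with $M=H$ to a component $\Gamma$ of $A_0$ which is not contracted. In case (b), $Y$ would be covered by lines and $\Gamma$ would meet $F$, against Lemma \ref{rankone}. So each such $\Gamma$ lies in a divisor $E_\Gamma$ as in (a). Since $H^2=em$, the Hodge index theorem shows that any two of these divisors are orthogonal. Let $E$ be one of them.

\emph{Step 1. Every component of $\dv\sigma_S$ is orthogonal to $E$.} Only contracted components have to be considered. The divisors $H-Z_y$ are base point free, and they are big as $Y$ is not a cone. So $(H-Z_y)\cdot E\ge1$ and $Z_y\cdot E\le1$. In particular $K\cdot E\ge-1$.

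Suppose that $Z_y\cdot E=1$ for some $y$. For each such $y$ let $G_y$ be the unique component of $Z_y$ with $G_y\cdot E>0$. It has multiplicity one in $Z_y$. Let $\mu_y\geq 0$ be its multiplicity in $\dv\sigma_S+Z_o$. Fix one such $y$ and put $M=H-Z_y$. Then $e=2$, $M\cdot E=1$ and $M^2\ge2(n-2)\ge16$.

The divisor $E$ is not contained in the fibers of a fibration. Otherwise the general fiber would have degree one on $M$, so it would be rational and $K\cdot E=-2$. Now let $G$ be any curve with $G\cdot E>0$. If $M\cdot G=0$, the sections of $M$ vanishing on $G$ have a moving part of degree zero on $E$, which defines such a fibration. So $M\cdot G>0$.

Suppose that all odd sections of $K+M$ vanish on $G$. Lemma \ref{reider} gives a nef divisor $E'$ with $M\cdot E'\le2$, which either contains $G$ or is an irreducible curve moving in a family. The Hodge index theorem gives $E\cdot E'=0$. In the first case this contradicts $G\cdot E>0$, and in the second we get a fibration again. So some odd section of $K+M$ does not vanish on $G$.

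By \eqref{adjoint} this shows $\mu_y\le1$, and $\mu_{y'}=0$ for every other point $y'$ with $Z_{y'}\cdot E=1$. Note that $K\cdot E=\sum\mu_{y'}-Z_o\cdot E$, summed over all such points including $y$, and that $K\cdot E$ is even. If there are at least two such points, all $\mu_{y'}$ vanish, and so does $Z_o\cdot E$. If there is only one, then $K\cdot E$ is the order of $\sigma_S$ along $G_y$ and lies in $[-1,1]$, so it is zero. In both cases no $G_{y'}$ occurs in $\dv\sigma_S$.

\emph{Step 2. If $\sigma_S$ is holomorphic or vanishes on every component of $E$, then $E$ is a fiber of an elliptic fibration.} By Step 1, $K\cdot E=0$. Contract $(-1)$-curves orthogonal to $E$ as long as possible, and let $E_1\subset S_1$ be the result. By the cone theorem $K_{S_1}+tE_1$ is nef for large $t$. It is orthogonal to $E_1$, so $K_{S_1}\equiv aE_1$ for some $a$.

If $a\ge0$, which is the case if $\sigma_S$ is holomorphic, then $S_1$ is minimal and $E_1$ is a curve of canonical type. So $E_1$ lies in the fibers of an elliptic fibration \cite{Mum69}. If $a<0$, then $S_1$ is rational or a $\PP^1$-bundle over an elliptic curve with nef anticanonical class. In the rational case $E_1$ moves, since $\cO_{E_1}(E_1)$ is trivial and $H^1(\cO)=0$. Two kinds of such bundles have no elliptic fibration. The Atiyah surface contains only one curve orthogonal to $K$, while here $\sigma_S$ has both zeros and poles on such curves. The surface $\PP(\cO\oplus N)$ with $N$ non-torsion of degree zero contains two such curves, and they support no divisor with trivial normal bundle. So in all cases we get the fibration.

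Its general fiber is an elliptic curve of degree at most $H\cdot E\le2$, so it is a double cover of a line. Thus $E\equiv F$ in the notation of Lemma \ref{rankone}.

\emph{Step 3.} Suppose that $A_0$ is not negative definite. By Step 1 it supports an effective divisor numerically proportional to $E$. Since $A_0$ is $\iota$-invariant, it then contains the support of some $E_\Gamma$, which we take as $E$. By Step 2, $E$ is a fiber. It is not multiple, since $\Gamma$ has multiplicity one. By Kodaira's canonical bundle formula, $\sigma_S$ vanishes on the scheme $E$, and by \eqref{adjoint} so do all odd sections of $K+H$. But $H-E$ is nef and big, so these sections surject onto $H^0(E,K+H)^{\mathrm{odd}}$, which is nonzero by semicontinuity. This contradiction proves the first assertion.

In the compact case it follows that $S$ is birational to a surface with trivial canonical bundle, which is abelian as $q>0$. By Step 2, $Y$ is a scroll over an elliptic curve, and $q=1$. It is not a cone, so $m\ge n+1$. The line bundle $K_C+\eta$ on the elliptic curve $C=C_b/\iota$ has $n+1$ sections, hence degree $n+1$. Its moving part $H|_C$ already has degree $m$. So $A_0\cap C_b=\emptyset$, contrary to our assumption.
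\end{proof}

As long as $A_0\neq0$, it has a component $\Gamma$ with $A_0\cdot\Gamma<0$. Then $K\cdot\Gamma<0$ and $\Gamma^2<0$, so $\Gamma$ is a $(-1)$-curve. The curve $\iota\Gamma$ is equal to $\Gamma$ or disjoint from it. Contracting both and repeating, we reach a surface $S_0$ with an action of $\iota$ on which $\sigma_S$ has no zeros.

\begin{theo}\label{affine}
In the affine case, $f$ has linear growth if and only if it has a spectral surface such that $\sigma_S$ has poles and $S$ is a blow-up of a surface on which $\sigma_S^{-1}$ is holomorphic.
\end{theo}

\begin{proof}
We have just proved one direction. Conversely, let such a surface be given. The regular sections $l\sigma_S$, $l\in L'$, show as in the proof of \eqref{adjoint} that $\cO(1)^n=T_B(-\log D)$ is contained in the upper extension of $\cF$. The Poisson surface has a nonzero effective anticanonical divisor, so $p_g(S)=0$. For a general line $\ell$, the space $H^1(\ell,V)$ is part of the second cohomology of a blow-up of $S$. So $\cF_\ell$ has no summand of degree at least two by \eqref{zucker}. The inclusion is therefore an equality, which means linear growth.
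\end{proof}

\begin{theo}\label{compact}
In the compact case, $f$ has a spectral surface which is a K3 or abelian surface, and $L$ is the space of all invariant sections of $H$.
\end{theo}

\begin{proof}
The form $\sigma_S$ has no poles, so $S_0$ is a K3 or abelian surface. By Proposition \ref{negative}, $H$ and $L$ descend to $S_0$. The last assertion is \eqref{adjoint}.
\end{proof}

\section{Polarization types}\label{s:pol}

In this section we apply Theorem \ref{compact} to the invariant of \cite{Wie16}. By Lemma \ref{end} the very general fiber has a unique primitive polarization. Its type $(d_1,\dots,d_n)$ is the \emph{polarization type} of $f$. Although it changes under isogenies, it is restricted by the monodromy.

\begin{theo}\label{types}
In the compact case $d_{n-3}/d_4$ is a power of two, and each prime factor of $d_n$ is at most $7$ or divides $n+1$.
\end{theo}

\begin{proof}
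Let $p$ be an odd prime, $\Lambda=H_1(X_x,\ZZ_p)$, and $\Lambda^\vee$ its dual with respect to the polarization. The lattices $\Lambda\cap p^j\Lambda^\vee$ induce a monodromy invariant filtration of $\Lambda/p$. Its $j$-th quotient has dimension $2\#\{i\mid v_p(d_i)=j\}$. So it suffices to find a composition factor of $\Lambda/p$ of codimension at most six, and of codimension zero if $p>7$ and $p\nmid n+1$.

Let $S$ be as in Theorem \ref{compact}, and let $\bar S$ be obtained by contracting the curves of degree zero on $H$. By the Brauer--Nesbitt theorem, $\Lambda/p$ and $M=H^1(C_b,\FF_p)^{\mathrm{odd}}$ have the same nontrivial composition factors. The odd part of the direct image of $\IC(\bar S,\FF_p)$ in $B^\vee$ is simple and self-dual, because $\bar S/\iota\to Y$ is finite and birational. Brylinski's bijection rests on Artin vanishing and the inversion formula, so it holds over $\FF_p$. The Radon transform of this sheaf has generic stalk $M$ and a single non-constant composition factor. By the projective bundle formula, its maximal constant subobject is given by the image $J\subset M$ of $H^1(\bar S_{\mathrm{reg}},\FF_p)^{\mathrm{odd}}$. By duality $J^\perp/(J\cap J^\perp)$ is irreducible. Its dimension is at least $2n+2q-2\dim J$.

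Let $S$ be a K3 surface and $j=\dim J$. There is a $(\ZZ/p)^j$-cover of $\bar S$ which is \'etale over $\bar S_{\mathrm{reg}}$. Its minimal resolution is a K3 or abelian surface with a symplectic action. In the first case $j\le2$, and $j=0$ for $p>7$, by \cite{Nik79}. In the second case the linear parts form a nontrivial group of odd order, which must be $\ZZ/3$. The translations commuting with it form a group of order nine. So $p=3$ and $j\le3$.

Let $S$ be abelian. Then $\dim J=2q\le4$, so the factor has codimension at most four in $\Lambda/p$. The codimension is zero if the intersection form is nondegenerate on $J$. For $e=1$ its Pfaffian is $h^0(H)=n+1$. For $e=2$ it is $H\cdot E$, where $E$ is the elliptic curve of translations commuting with $\iota$. If $p$ divides $H\cdot E$, then the $\iota$-invariant part of the $p$-primary part of the kernel of the polarization $H$ is nonzero and nondegenerate. Its Heisenberg group acts on $L$, so $p$ divides $\dim L=n+1$.
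\end{proof}

\end{document}
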